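\documentclass[12pt]{amsart}

\usepackage{amssymb}
\usepackage{amsmath}

\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\M}{\mathsf{M}}
\newcommand{\fplus}{\mathbin{+_{\LL}}}

\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Td}{Td}
\DeclareMathOperator{\ord}{ord}

\newtheorem{mainTheorem}[subsection]{Main Theorem}
\newtheorem{connTheorem}[subsection]{Connectedness Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{question}[subsection]{Question}
\theoremstyle{definition}
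\newtheorem{definition}[subsection]{Definition}
\newtheorem{remark}[subsection]{Remark}
\newtheorem{sectionItem}[subsection]{}

\begin{document}

\title[Zero-cycles on varieties of low degree]{Zero-cycles on varieties of low degree over $p$-adic fields and their function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $F$ be a finitely generated extension of $\Q_p$ of transcendence degree $m\geq 0$, and let $X\subset\PP^N_F$ be defined by forms of degrees $d_i$ with $\sum d_i^{m+2}\leq N$. We show that $\CH_0(X)=\Z$ if $p$ exceeds every $d_i$, and that $\CH_0(X)[1/p]=\Z[1/p]$ for all $p$. For $m=0$ this answers, away from $p$, a question going back to Colliot-Th\'el\`ene. The main step is a connectedness theorem for the generic complete intersection, which we prove by counting polynomial curves in algebraic cobordism.
\end{abstract}

\maketitle

\section{Introduction}

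\noindent
For a projective scheme $X$ over a field, let $A_0(X)$ be the kernel of the degree map $\CH_0(X)\to\Z$. Colliot-Th\'el\`ene \cite{CT} put forward the triviality of $A_0$ and of $R$-equivalence over fields of dimension two, in particular over $p$-adic fields, as a test for the higher analogues of rational connectedness. The basic examples of such varieties are the complete intersections with $\sum d_i^2\leq N$, see \cite{dJS}. For them the question on $A_0$ reads as follows.

\begin{question}\label{question}
Let $K$ be a finite extension of $\Q_p$, and let $X\subset\PP^N_K$ be a smooth complete intersection of multidegree $(d_1,\dots,d_r)$, with $d_1^2+\dots+d_r^2\leq N$. Is $A_0(X)=0$?
\end{question}

We show that the answer is yes when $p>\max d_i$, and that in any case $A_0(X)$ is a $p$-primary torsion group. Smoothness plays no role, and the result extends to function fields over $K$.

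\begin{mainTheorem}\label{th-main}
Let $F$ be a finitely generated extension of $\Q_p$ of transcendence degree $m\geq0$. Let $X\subset\PP^N_F$ be the closed subscheme defined by arbitrary forms of positive degrees $d_1,\dots,d_r$, where
$$d_1^{\,m+2}+\dots+d_r^{\,m+2}\leq N .$$
\begin{enumerate}
\item[(a)] If $p>\max d_i$, then $\deg:\CH_0(X)\to\Z$ is an isomorphism.
\item[(b)] For every $p$, the degree map becomes an isomorphism after inverting $p$.
\item[(c)] Let $\ell$ be a prime, with $\ell\neq p$ or $\ell>\max d_i$. Any two points of $X(F)$ become $R$-equivalent over a finite extension of $F$ of degree prime to $\ell$.
\end{enumerate}
\end{mainTheorem}

We do not determine the $p$-primary part of $A_0(X)$ when $p\leq\max d_i$. Its vanishing would follow from resolution of singularities, see Remark \ref{rem-p}. The bound on $N$ is optimal up to an additive constant: there are examples with $A_0(X)\neq0$ and $N=\sum d_i^{m+2}-2^{m+2}+1$, for every $p$ and every $r$, see Remark \ref{rem-sharp}.

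Question \ref{question} was known to have a positive answer for quadrics, for intersections of two quadrics \cite{CTSSD}, for cubic hypersurfaces with $N\geq11$ (Madore \cite{Madore}), and in the case of good, separably rationally connected reduction (Koll\'ar and Szab\'o \cite{KS}). Pirutka \cite{Pirutka} proved the analogous statement over $\mathbb{C}((t))$ and over function fields of complex curves, which are fields of dimension one.

In general one can try to join two points of $X$ by two lines. For each equation of degree $d$, the point where the lines meet has to satisfy equations of degrees $1,1,\dots,d-1,d-1,d$. These degrees add up to $d^2$, but their squares add up to $d(2d^2+1)/3$. So the theorem of Ax and Kochen \cite{AK} gives $A_0(X)=0$ over $K$ only under a cubic bound on $N$, and only for $p$ outside a finite set which depends on $r$ as well as on the degrees. In Theorem \ref{th-main} the condition on $p$ does not involve $r$. This is what allows us to pass to function fields by the method of Tsen and Lang \cite{Lang}.

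The surjectivity of the degree in (b) is the prime-to-$p$ part of a property conjectured by Kato and Kuzumaki \cite{KK}. It needs only the simpler half of our argument. Our concern is the injectivity.

The proof has an arithmetic part and a geometric part. They are linked by the ideal $I=(\ell,v_1)$ of the Lazard ring. In section \ref{sec-points} we show that a smooth projective variety over $K$ whose cobordism class is not in $I$ has a point of degree prime to $\ell$, if $\ell\neq p$. The use of Gabber's alterations there follows Esnault, Levine and Wittenberg \cite{ELW} and Wittenberg \cite{Wittenberg}, who work with Euler characteristics. Ideals such as $I$ play a similar role in fixed point theorems for abelian $\ell$-groups \cite{CF,Haution}.

The geometric part is the Connectedness Theorem \ref{th-conn}. It says that on the generic complete intersection through two given points, with $\sum d_i^2\leq N$, the two points become $R$-equivalent over the function field of a variety whose class is not in $I$. To prove it we consider curves $v_0+v_1u+\dots+v_eu^e$ and give $v_j$ the weight $j$, as in Givental's circle action on spaces of polynomial maps \cite{Givental}. Modulo $I$, a variable or an equation of weight $j$ counts for the square of the $\ell$-part of $j$, rather than for $j^2$. The sum of these counts over $j\leq e$ grows like $e^2$ rather than $e^3$, and this turns the cubic bound into a quadratic one. The bookkeeping is done by a numerical invariant modelled on the cohomological index in theorems of Borsuk--Ulam type \cite{FH}. Numerical equivalence in such theories, over purely transcendental extensions, has been studied by Vishik \cite{Vishik}.

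Section \ref{sec-cob} collects what we need about algebraic cobordism. The count is carried out in section \ref{sec-count}, the Connectedness Theorem is proved in section \ref{sec-conn}, and the Main Theorem is deduced in section \ref{sec-main}.

\begin{sectionItem}\emph{Terminology and notation.}
A \emph{variety} is an integral quasi-projective scheme over a field. It need not be geometrically integral. A \emph{$p$-adic field} is a finite extension of $\Q_p$. For a projective scheme $X$ over a field $k$, \emph{$R$-equivalence} is the equivalence relation on $X(k)$ generated by $\gamma(0)\sim\gamma(\infty)$ for the $k$-morphisms $\gamma:\PP^1\to X$. It implies rational equivalence.

Throughout, $\ell$ is a prime number, and $j_\ell$ is the largest power of $\ell$ dividing the positive integer $j$.
\end{sectionItem}

\section{Cobordism modulo $(\ell,v_1)$}\label{sec-cob}

\begin{sectionItem}\emph{The Lazard ring.}
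Let $\LL$ be the Lazard ring. We write $s\fplus t$ for the universal formal group law and $[j]t$ for the $j$-fold formal sum of $t$. Let $v_1$ be the coefficient of $t^\ell$ in $[\ell]t$, and put $I=(\ell,v_1)$. The rings $\LL/\ell$ and $\LL/I$ are integral domains of characteristic $\ell$. The series $[\ell]t$ has order exactly $\ell$ over the first ring, and order exactly $\ell^2$ over the second \cite[Appendix A2]{Ravenel}. Let $\Lambda$ be the fraction field of $\LL/I$. For every $j\geq1$ we then have
\begin{equation}\label{eq-order}
[j]t=(\text{unit})\cdot t^{\,j_\ell^2}\qquad\text{in }\Lambda[[t]].
\end{equation}
\end{sectionItem}

\begin{sectionItem}\emph{Algebraic cobordism.}
Let $k$ be a field of characteristic zero. We use the following results of Levine and Morel \cite{LM}.

To a quasi-projective $k$-scheme $T$ is attached an $\LL$-module $\Omega(T)$, generated by the classes of projective morphisms $W\to T$ with $W$ a smooth variety. It has push-forwards for projective morphisms, and pull-backs for smooth morphisms and for extensions of $k$. It also has refined pull-backs for regular immersions, compatible with push-forward. For smooth $T$ it is a ring, and the projection formula holds. For $Z\subset T$ closed, the \emph{localization sequence}
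$$\Omega(Z)\to\Omega(T)\to\Omega(T\setminus Z)\to0$$
is exact. Pull-back to a vector bundle is an isomorphism, and the projective bundle formula holds. First Chern classes satisfy $c_1(\cL\otimes\cL')=c_1(\cL)\fplus c_1(\cL')$. If $Z$ is the zero scheme of any section of $\bigoplus\cL_j$ on a smooth $T$, then $\prod c_1(\cL_j)$ comes from $\Omega(Z)$.

One has $\Omega(\Spec k)=\LL$. Thus a smooth projective $k$-scheme $V$ has a class $[V]\in\LL$, which does not change when $k$ is extended. Finally there is the \emph{degree formula} \cite[Theorem 4.4.7]{LM}. If $V'\to V$ is a generically finite morphism of degree $\nu$ between smooth projective varieties, then $[V']-\nu[V]$ is an $\LL$-linear combination of classes of smooth projective varieties of smaller dimension which map to $V$.
\end{sectionItem}

\begin{definition}
Put $\M(T)=\Omega(T)\otimes_\LL\Lambda$. For projective $T$, let $\int:\M(T)\to\Lambda$ be the push-forward to $\Spec k$. We call $T$ \emph{essential} if $\int$ is not the zero map. Equivalently, some smooth projective variety $W$ with $[W]\notin I$ maps to $T$.

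If $V$ is smooth and projective, then $a\in\M(V)$ is \emph{numerically trivial} if $\int aa'=0$ for all $a'\in\M(V)$.
\end{definition}

The numerically trivial classes form an ideal. By the projection formula they are preserved by push-forward.

\begin{lemma}\label{lem-generic}
Let $P$ be a smooth $k$-variety, and let $\cE=\bigoplus\cL_j$ be a sum of line bundles which is generated by a finite dimensional space $\Gamma$ of sections. Let $k'$ be the function field of the affine space $\Gamma$, and let $B\subset P_{k'}$ be the zero scheme of the generic section. Then $B$ is smooth, and it is empty or of codimension $\operatorname{rank}\cE$. The restriction map $\M(P)\to\M(B)$ is surjective. Hence the image of $\M(B)$ in $\M(P_{k'})$ lies in the ideal generated by $\prod c_1(\cL_j)$.
\end{lemma}

\begin{proof}
The universal zero scheme in $P\times\Gamma$ is a vector bundle over $P$, and $B$ is its generic fibre over $\Gamma$. This gives the first assertion. A generator of $\Omega(B)$ spreads out over a dense open subset of $\Gamma$, and then extends to the whole vector bundle by the localization sequence. So it comes from $P$. The last assertion follows from the projection formula.
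\end{proof}

\begin{lemma}\label{lem-special}
Let $\cW$ be a smooth $k$-scheme and $\cW\to\A^s_k$ a projective morphism whose generic fibre $W$ satisfies $[W]\notin I$. Then the fibre over every $k$-rational point is essential.
\end{lemma}

\begin{proof}
The class of $\cW$ in $\Omega(\A^s_k)=\LL$ equals $[W]$, as one sees by restricting to the generic point. Hence the refined pull-back of $1\in\Omega(\cW)$ to the given fibre has push-forward $[W]$.
\end{proof}

\section{Points of degree prime to $\ell$}\label{sec-points}

\begin{proposition}\label{prop-points}
Let $K$ be a $p$-adic field and $\ell\neq p$. Every essential projective $K$-scheme has a closed point of degree prime to $\ell$.
\end{proposition}

We first treat varieties with a good model. Here $\ell=p$ is allowed.

\begin{lemma}\label{lem-model}
Let $V$ be a smooth projective $K$-variety which is the generic fibre of a regular, flat, projective $\cO_K$-scheme $\cV$ whose reduced special fibre has strict normal crossings. If $\ell$ divides the degree of every closed point of $V$, then $[V]\in I$.
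\end{lemma}

\begin{proof}
We use the description of cobordism classes by Chern numbers. Put $\exp(t)=t+b_1t^2+b_2t^3+\cdots$, with indeterminates $b_i$. Then $\LL$ is identified with a subring of $\Z[b_1,b_2,\dots]$ in such a way that $\exp(s+t)=\exp(s)\fplus\exp(t)$. Let $\Td$ be the multiplicative characteristic class given by the series $t/\exp(t)$. For a smooth projective $Y$ over any field, $\deg\Td(T_Y)$ lies in $\LL$ \cite[Theorem 8.2]{Merkurjev}. In characteristic zero it is $[Y]$.

More generally, suppose that $Y$ is connected and that its field of constants has degree $\nu$ over the base field. For divisors $E_1,\dots,E_s$ on $Y$ and a power series $g$ with coefficients in $\LL$, we have
\begin{equation}\label{eq-integral}
\deg\big(g(\exp E_1,\dots,\exp E_s)\Td(T_Y)\big)\in\nu\,\LL .
\end{equation}
Indeed the $\nu$ geometric components contribute equally, so we may assume that the base field is algebraically closed. By the formal group law we may assume that the $E_i$ are very ample and that $g$ is a monomial. The left hand side is then the class of a smooth complete intersection in $Y$.

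Write the special fibre of $\cV$ as $\sum_{i=1}^s m_iD_i$. Let $\nu_i$ be the degree, over the residue field of $K$, of the field of constants of $D_i$. Then $\ell$ divides $m_i\nu_i$ for each $i$ (compare \cite{CTS}). For otherwise the Lang--Weil estimate gives a closed point of degree prime to $\ell$ which lies on $D_i$ and on no other component. Lifts of a regular system of parameters of $D_i$ at this point cut out a closed point of $V$ whose degree is $m_i$ times as large, hence prime to $\ell$.

Let $T$ be the virtual tangent bundle of the local complete intersection morphism $\cV\to\Spec\cO_K$. For a monomial $D_i\,G$ in $D_1,\dots,D_s$, let $\langle D_i\,G\rangle$ be the degree, over the residue field of $K$, of the restriction of $G\Td(T)$ to $D_i$. This does not depend on the choice of the factor $D_i$, and it is zero if $\deg G>\dim V$. We extend $\langle\ \rangle$ linearly to power series without constant term.

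Put $y_i=\exp D_i$ and let $g\in\LL[[y_1,\dots,y_s]]$. In the Grothendieck group of $D_i$ we have $T|_{D_i}=T_{D_i}+\cO(D_i)|_{D_i}-\cO$. So \eqref{eq-integral} gives
\begin{equation}\label{eq-yi}
\langle y_i\,g\rangle=\deg\big(g|_{D_i}\Td(T_{D_i})\big)\in\nu_i\,\LL .
\end{equation}
Put $f=\exp(\sum m_iD_i)$. The divisor $\sum m_iD_i$ is principal, so its product with a nonconstant monomial is killed by $\langle\ \rangle$. Also $\langle\sum m_iD_i\rangle=[V]$ by flatness. Hence
\begin{equation}\label{eq-f}
\langle f\,g\rangle=g(0)\,[V].
\end{equation}

Now let $t=\exp\big(\sum_{\ell\mid m_i}(m_i/\ell)D_i\big)\in\LL[[y_1,\dots,y_s]]$. Then $f\equiv[\ell]t$ modulo the $y_i$ with $\ell\nmid m_i$, and $\ell$ divides $\nu_i$ for these $i$. Put $a_j=\langle t^j\rangle$ for $j\geq1$. These elements lie in $\LL$ and vanish for large $j$. Write $[\ell]t\equiv\sum_{j\geq\ell}c_jt^j$ modulo $\ell$, so that $c_\ell=v_1$. Taking $g=t^n$ in \eqref{eq-f} and using \eqref{eq-yi}, we find in $\LL/\ell$ that
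$$\sum_{j\geq\ell}c_ja_j=[V],\qquad\qquad\sum_{j\geq\ell}c_ja_{j+n}=0\quad\text{for }n\geq1 .$$
Since $v_1$ is not a zero divisor in $\LL/\ell$, descending induction shows that $a_j=0$ in $\LL/\ell$ for all $j>\ell$. Therefore $[V]\equiv v_1a_\ell$ modulo $\ell$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-points}]
Let $V$ be a smooth projective $K$-variety all of whose closed points have degree divisible by $\ell$. It suffices to show that $[V]\in I$, and we do this by induction on $\dim V$. The hypothesis on closed points passes to every variety which maps to $V$.

By Gabber's theorem \cite[Theorem 2.4]{IT} there is a generically finite morphism $V'\to V$, of degree $\nu$ prime to $\ell$, such that $V'$ has a model as in Lemma \ref{lem-model}. (The model is obtained over the ring of integers of a finite extension of $K$, and we regard it as an $\cO_K$-scheme.) So $[V']\in I$. The degree formula and the induction hypothesis give $\nu[V]\in I$. Hence $[V]\in I$.
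\end{proof}

\section{Counting with $\ell$-adic weights}\label{sec-count}

\noindent
For an integer $n\geq0$ with $\ell$-adic expansion $n=\sum n_i\ell^i$, $0\leq n_i<\ell$, put
$$w(n)=\sum n_i\ell^{2i},\qquad\qquad S(n)=\sum_{j=1}^n j_\ell^2 .$$
Then $w(n)\leq n^2$ and $w(\ell n)=\ell^2w(n)$. From $w(n)-w(n-1)=(\ell\,n_\ell^2+1)/(\ell+1)$ we obtain $S(n)=\big((\ell+1)w(n)-n\big)/\ell$. In particular, when $e$ runs through the powers of $\ell$,
\begin{equation}\label{eq-S}
S(e-1)=\frac{e(e-1)}{\ell},\qquad\qquad\lim_{e\to\infty}\frac{S(ne)}{S(e)}=w(n).
\end{equation}

In this section and the next we fix $r\geq1$, degrees $d_1,\dots,d_r\geq2$, and $N\geq\sum d_i^2$. We put $\delta_i=(d_i)_\ell$. Consider the following elements of $\Lambda[[h,z]]$:
$$\Pi_e=\prod_{j=1}^e\big(h\fplus[j]z\big),\qquad\qquad\varepsilon_e=\prod_{i=1}^r\prod_{j=1}^{d_ie}\big([d_i]h\fplus[j]z\big).$$

\begin{lemma}\label{lem-count}
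Let $\mu\geq1$ be an integer such that $\Pi_e^{\,\mu}\,\varepsilon_e$ lies in the ideal $(h^\mu,\Pi_e^{N+1})$ for every power $e$ of $\ell$. Then $\mu\geq N+1-\sum d_i\delta_i$.
\end{lemma}

\begin{proof}
Give $z$ the weight $1$, and give $h$ an irrational weight $\theta>e^2$. Every nonzero series has a unique monomial of least weight, its \emph{initial monomial}, and this is multiplicative. By \eqref{eq-order}, the initial monomial of $\Pi_e$ is $z^{S(e)}$. That of $[d_i]h\fplus[j]z$ is $h^{\delta_i^2}$ if $\theta\delta_i^2<j_\ell^2$, and it is $z^{j_\ell^2}$ otherwise. Let $h^\sigma z^\tau$ be the initial monomial of $\varepsilon_e$. We claim that
\begin{equation}\label{eq-claim}
\sigma<\mu\quad\Longrightarrow\quad \mu S(e)+\tau\geq(N+1)S(e).
\end{equation}
Indeed, write $\Pi_e^{\,\mu}\varepsilon_e\equiv\beta\,\Pi_e^{N+1}$ modulo $h^\mu$, where $\beta$ has degree less than $\mu$ in $h$. If $\sigma<\mu$, then $\beta\neq0$ and the initial monomials of both sides have degree less than $\mu$ in $h$. So they are equal, and \eqref{eq-claim} follows.

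First take $\theta$ very large. Then $\sigma=0$ and $\tau=\sum S(d_ie)$. Dividing \eqref{eq-claim} by $S(e)$ and letting $e$ tend to infinity, we get
$$\mu-1\ \geq\ N-\sum w(d_i)\ \geq\ \sum\big(d_i^2-w(d_i)\big).$$
Write $d_i=a_i\delta_i$. As $\ell\nmid a_i$, we have $w(a_i)=w(a_i-1)+1\leq(a_i-1)^2+1$. Hence
$$\mu-1\ \geq\ \sum 2(a_i-1)\,\delta_i^2 .$$

Next take $e^2<\theta<\ell^2e^2$. Now the factor with indices $i,j$ contributes a power of $h$ exactly when $\ell e\delta_i$ divides $j$. For given $i$ this happens $\lfloor a_i/\ell\rfloor\leq a_i-1$ times. So $\sigma\leq\mu-1$ by the previous inequality. For the other $j$ we have $j_\ell=\gcd(j,e\delta_i)$, so that
$$\tau\ \leq\ \sum_i\sum_{j=1}^{d_ie}\gcd(j,e\delta_i)^2\ =\ \sum_i a_i\,S(e\delta_i).$$
Applying \eqref{eq-claim} and \eqref{eq-S} once more, we obtain $\mu\geq N+1-\sum a_i\delta_i^2$.
\end{proof}

\section{The Connectedness Theorem}\label{sec-conn}

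\noindent
Let $x$ and $y$ be the first two standard basis vectors of $\Q^{N+1}$. We denote the corresponding points of $\PP^N$ by the same letters. Let $\mathbf{A}$ be the affine space over $\Q$ of all tuples $(f_1,\dots,f_r)$ of forms of degrees $d_1,\dots,d_r$ which vanish at $x$ and $y$. Let $\cX\subset\PP^N\times\mathbf{A}$ be their universal zero scheme. By a \emph{ground field} we mean the function field $k$ of $\mathbf{A}\times\A^s$ for some $s\geq0$. We write $X_k$ for the fibre of $\cX$ over $\Spec k$.

\begin{connTheorem}\label{th-conn}
Let $\ell$ be any prime and $N\geq\sum d_i^2$. There exist a ground field $k$ and a smooth projective $k$-variety $W$, with $[W]\notin I$, such that $x$ and $y$ are $R$-equivalent on $X_k$ over the function field $k(W)$.
\end{connTheorem}

The proof is given in \ref{prf-conn}, after three lemmas. We put
$$b=N-\sum\delta_i^2\geq0 .$$
The letter $h$ denotes $c_1(\cO(1))$ on $\PP^N$, and also its pull-back to any scheme over $\PP^N$.

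\begin{sectionItem}\label{obs-special}\emph{Specialization of $R$-equivalence.}
If two sections of a projective scheme over a discrete valuation ring are $R$-equivalent in the generic fibre, then they are $R$-equivalent in the special fibre (Madore, Koll\'ar; see \cite{CT,Kollar}). Dividing out a regular system of parameters one element at a time, we deduce the following. If two sections of a projective scheme over a smooth variety are $R$-equivalent over the generic point, then they are $R$-equivalent over the residue field of every point.
\end{sectionItem}

\begin{lemma}\label{lem-X}
Let $k$ be a ground field. Then $X_k$ is smooth of dimension $N-r\geq1$. Every element of $\M(X_k)$ has the form $A(h)+c\,[x]+c'\,[y]$, with $A\in\Lambda[h]$ and $c,c'\in\Lambda$. On $X_k$ we have $\int h^b\neq0$, and $\int h^j=0$ for $j>b$.
\end{lemma}

\begin{proof}
As $d_i\geq2$, the forms of degree $d_i$ vanishing at $x$ and $y$ generate $\cO(d_i)$ on $\PP^N\setminus\{x,y\}$, and their differentials at $x$, and likewise at $y$, are arbitrary. So the first two assertions follow from Lemma \ref{lem-generic} and the localization sequence. The class of $X_k$ in $\M(\PP^N)$ is $\prod[d_i]h$. By \eqref{eq-order} this is a unit times $h^{N-b}$, which gives the last assertion.
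\end{proof}

\begin{definition}
A \emph{family through $x$} is a smooth projective variety $V$ over a ground field $k$, together with a morphism $\varphi:V\to X_k$, such that the point of $X_k(k(V))$ given by $\varphi$ is $R$-equivalent to $x$. Its \emph{width} is the least $n\geq0$ such that $h^n$ is numerically trivial on $V$. Families through $y$ are defined in the same way.
\end{definition}

By Lemma \ref{lem-X} and the projection formula, every width is at most $b+1$. Let $\mu$ be the largest width of a family through $x$, over all ground fields. The point $x$ has width $1$, so
\begin{equation}\label{eq-mu}
1\leq\mu\leq b+1 .
\end{equation}
By symmetry, $\mu$ is also the largest width of a family through $y$. Enlarging the ground field cannot decrease the width. So a family of width $\mu$ keeps that width over every larger ground field.

\begin{sectionItem}\label{set-curves}\emph{Polynomial curves.}
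Let $\varphi:P\to X_k$ be a family through $x$. Put $\cH=\varphi^*\cO(1)$, and let $v_0\in H^0(P,\cH)^{N+1}$ be the vector of sections which defines $\varphi$. Let $\cZ$ be a second line bundle on $P$, and $z=c_1(\cZ)$. Suppose we are given vectors
$$v_j\in H^0(P,\cH\otimes\cZ^j)^{N+1},\qquad 1\leq j\leq e .$$
The coefficient of $u^j$ in $f_i(v_0+v_1u+\dots+v_eu^e)$ is a section of $\cH^{d_i}\otimes\cZ^j$, and it vanishes for $j=0$. Let $Z_e\subset P$ be the zero scheme of all these coefficients. For $0\leq j<e$, let $Z_j\subset Z_e$ be defined by $v_{j+1}=\dots=v_e=0$. Note that $Z_0$ is simply the zero scheme of $(v_1,\dots,v_e)$ in $P$.

For $0\leq j\leq e$, let $J_j\subset\M(P)$ be the sum of the image of $\M(Z_j)$ and the ideal of numerically trivial classes.
\end{sectionItem}

\begin{lemma}\label{lem-lower}
In the situation of \ref{set-curves} we have $(h\fplus[j]z)^\mu\,J_j\subset J_{j-1}$ for $1\leq j\leq e$.
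\end{lemma}

\begin{proof}
It suffices to treat the class of a morphism $W\to Z_j$, with $W$ a smooth projective variety. Let $U\subset W$ be the open subset where $v_j\neq0$. Its complement maps to $Z_{j-1}$, so we may assume that $U$ is not empty. Choose a projective birational morphism $\rho:W'\to W$ which is an isomorphism over $U$, such that $W'$ is smooth and $v_j$ defines a morphism $\psi:W'\to\PP^N$.

Over $k(W)$, the vector $v_0+v_1u+\dots+v_ju^j$ defines a morphism $\PP^1\to X_{k(W)}$ which sends $0$ to the point $v_0$ and $\infty$ to the point $v_j$. By \ref{obs-special}, the first of these points is $R$-equivalent to $x$ over $k(W)$. So $\psi$ maps $W'$ to $X_k$ and makes it a family through $x$. By the definition of $\mu$, the class $c_1(\psi^*\cO(1))^\mu$ is numerically trivial on $W'$.

On $U$ the line bundles $\psi^*\cO(1)$ and $\cH\otimes\cZ^j$ are isomorphic. Hence
$$(h\fplus[j]z)^\mu-\rho_*\big(c_1(\psi^*\cO(1))^\mu\big)\in\M(W)$$
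restricts to zero on $U$, and so it comes from $W\setminus U$. Pushing forward to $P$ proves the lemma.
\end{proof}

\begin{lemma}\label{lem-width}
We have $\mu\geq N+1-\sum d_i\delta_i$.
\end{lemma}

\begin{proof}
Let $V$ be a family through $x$ of width $\mu$. Fix a power $e$ of $\ell$ and an integer $n\geq1$. We apply \ref{set-curves} to $P=V\times\PP^n$, with $\cZ$ the pull-back of $\cO_{\PP^n}(1)$. The bundles $\cH\otimes\cZ^j$ are globally generated. After enlarging the ground field we may take for $(v_1,\dots,v_e)$ the generic section, as in Lemma \ref{lem-generic}.

The equations of $Z_e$ show that $\varepsilon_e\in J_e$. Hence $\Pi_e^{\,\mu}\varepsilon_e\in J_0$ by Lemma \ref{lem-lower}. By Lemma \ref{lem-generic}, this means that $\Pi_e^{\,\mu}\varepsilon_e$ is a multiple of $\Pi_e^{N+1}$ modulo numerically trivial classes.

Let $R$ be the quotient of $\M(V)$ by the numerically trivial classes. We have $\M(P)=\M(V)[z]/(z^{n+1})$, and the pairing on $\M(\PP^n)$ is perfect. So the corresponding quotient of $\M(P)$ is $R[z]/(z^{n+1})$. The subalgebra of $R$ generated by $h$ is $\Lambda[h]/(h^\mu)$. This ring is injective as a module over itself, so it is a direct summand of $R$ as a module. Projecting onto it, we find that
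$$\Pi_e^{\,\mu}\,\varepsilon_e\in(h^\mu,\ \Pi_e^{N+1},\ z^{n+1})\subset\Lambda[[h,z]].$$
This holds for every $n$. By Krull's intersection theorem we may omit $z^{n+1}$, and Lemma \ref{lem-count} applies.
\end{proof}

\begin{sectionItem}\label{prf-conn}\emph{Proof of the Connectedness Theorem \ref{th-conn}.}
We distinguish two cases.

\smallskip
\emph{First case: every $d_i$ is a power of $\ell$.} Assume that the theorem is false. Let $e$ be a large power of $\ell$, and put
$$n=(N+1)\,S(e-1)+e^2 .$$
We apply \ref{set-curves} to $P=\PP^n$, with $\cZ=\cO(1)$ and with the constant morphism $\varphi=x$. Thus $\cH$ is trivial, $h=0$ and $v_0=x$. Over a suitable ground field $k$, let $(v_1,\dots,v_{e-1},\lambda)$ be the generic section of $\bigoplus_{j=1}^{e-1}\cO(j)^{N+1}\oplus\cO(e)$, and put $v_e=\lambda y$.

We claim that $J_e=J_{e-1}$. Let $W\to Z_e$ be a smooth projective variety on which $\lambda$ is not identically zero. The curve $x+v_1u+\dots+\lambda y\,u^e$ joins $x$ to $y$ over $k(W)$. By \ref{obs-special}, $x$ and $y$ are then $R$-equivalent over the function field of every smooth projective variety which maps to $W$. By our assumption $W$ is not essential. So its class is numerically trivial, which proves the claim.

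The coefficient of $u^{d_ie}$ in the $i$-th equation is $\lambda^{d_i}f_i(y)=0$. So $Z_e$ is cut out by the coefficients with $0<j<d_ie$, and \eqref{eq-order} shows that $J_e$ contains $z^{\sum S(d_ie-1)}$. By the claim and Lemma \ref{lem-lower}, the product of this element with $z^{\mu S(e-1)}$ lies in $J_0$. On $\PP^n$ no nonzero class is numerically trivial. Hence Lemma \ref{lem-generic} shows that $J_0$ is contained in the ideal $(z^n)$ of $\Lambda[z]/(z^{n+1})$. Therefore
$$\mu\,S(e-1)+\sum S(d_ie-1)\ \geq\ (N+1)\,S(e-1)+e^2 .$$
In the present case \eqref{eq-mu} says that $\mu\leq N+1-\sum d_i^2$. Using \eqref{eq-S} we conclude that
$$e^2\ \leq\ \sum\big(S(d_ie-1)-d_i^2\,S(e-1)\big)\ =\ \frac{e}{\ell}\sum(d_i^2-d_i).$$
This is false for large $e$.

\smallskip
\emph{Second case: some $d_i$ is not a power of $\ell$.} Lemma \ref{lem-width} gives $\mu-1\geq\sum d_i(d_i-\delta_i)\geq1$. It also gives
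\begin{equation}\label{eq-half}
2(b-\mu+1)\ \leq\ \sum 2(d_i\delta_i-\delta_i^2)\ \leq\ \sum(d_i^2-\delta_i^2)\ \leq\ b .
\end{equation}
It suffices to find a family through $x$ and a family through $y$, over a common ground field $k$, whose fibre product over $X_k$ is essential. Indeed, let $W$ be a smooth projective variety with $[W]\notin I$ which maps to this fibre product. By \ref{obs-special}, the resulting point of $X_k(k(W))$ is $R$-equivalent to both $x$ and $y$.

Choose families $\varphi:V\to X_k$ through $x$ and $\varphi':V'\to X_k$ through $y$, both of width $\mu$. There is a class $\alpha\in\varphi_*\M(V)$ with $\int h^{\mu-1}\alpha\neq0$. Write $\alpha=A(h)+c[x]+c'[y]$ as in Lemma \ref{lem-X}. Since $\mu-1\geq1$, the class $h^{\mu-1}$ kills $[x]$ and $[y]$. Hence $\ord_hA\leq b-\mu+1$. In the same way we obtain $\alpha'\in\varphi'_*\M(V')$ and a polynomial $A'$. Note that a product of two point classes on $X_k$ is zero.

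If $A(0)\neq0$, then $\int\alpha\,[y]=A(0)\neq0$. By refined pull-back, $\alpha\,[y]$ comes from $V\times_{X_k}\{y\}$, which is therefore essential. The case $A'(0)\neq0$ is symmetric.

If $A(0)=A'(0)=0$, then $\alpha\alpha'=A(h)A'(h)$. By \eqref{eq-half}, the order $j$ of $AA'$ is at most $b$. So $\int h^{b-j}\alpha\alpha'\neq0$ by Lemma \ref{lem-X}. By refined pull-back along the diagonal of $X_k$, this class comes from $V\times_{X_k}V'$, which is therefore essential. \qed
\end{sectionItem}

\section{Proof of the Main Theorem}\label{sec-main}

\noindent
We first combine the Connectedness Theorem with Proposition \ref{prop-points}.

\begin{lemma}\label{lem-padic}
Let $K$ be a $p$-adic field, and let $X\subset\PP^N_K$ be defined by forms $f_i$ of positive degrees $d_i$ with $\sum d_i^2\leq N$. Assume that $\ell\neq p$ or $\ell>\max d_i$. Then $X$ has a closed point of degree prime to $\ell$, and any $x,y\in X(K)$ become $R$-equivalent over a finite extension of degree prime to $\ell$.
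\end{lemma}

\begin{proof}
Suppose first that $\ell>\max d_i$. By B\'ezout's theorem in its refined form \cite{Fulton}, a subscheme of $\PP^N$ defined by at most $N$ forms carries a zero-cycle whose degree is the product of their degrees. If these degrees are less than $\ell$, it therefore has a closed point of degree prime to $\ell$. This applies to $X$. It also applies to the scheme of all $v$ such that $f_i(x+uv)$ and $f_i(y+uv)$ vanish identically in $u$, which is defined by $\sum(2d_i-1)\leq N$ forms. A point $v$ of that scheme is $R$-equivalent to both $x$ and $y$.

Now suppose that $\ell\neq p$. The class $\prod[d_i]h\in\M(\PP^N)$ comes from $X$, and it is nonzero by \eqref{eq-order}. Its product with a suitable power of $h$ has nonzero integral. So $X$ is essential, and Proposition \ref{prop-points} gives a closed point of degree prime to $\ell$.

For the second assertion we remove the linear equations by passing to a linear subspace. This preserves the inequality. So we may assume that $r\geq1$, that all $d_i\geq2$, and that $x\neq y$. After a change of coordinates, $x$ and $y$ are the points of section \ref{sec-conn}.

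Let $W$ be given by Theorem \ref{th-conn}, over the function field of $\mathbf{A}\times\A^s$. By resolution of singularities, $W$ is the generic fibre of a projective morphism $\cW\to\mathbf{A}\times\A^s$, with $\cW$ a smooth variety over $\Q$. By \ref{obs-special}, the sections $x$ and $y$ of $\cX\times_{\mathbf{A}}\cW$ are $R$-equivalent over every point of $\cW$.

The fibre of $\cW$ over the $K$-rational point $((f_i),0)$ is essential by Lemma \ref{lem-special}. By Proposition \ref{prop-points} it has a closed point whose residue field $K'$ has degree prime to $\ell$ over $K$. The pull-back of $\cX$ to this point is $X_{K'}$. So $x$ and $y$ are $R$-equivalent over $K'$.
\end{proof}

\begin{sectionItem}\emph{Proof of the Main Theorem \ref{th-main}.}
Let $\ell$ be a prime with $\ell\neq p$ or $\ell>\max d_i$. We first show that both conclusions of Lemma \ref{lem-padic} hold for $X$ over $F$. For $m=0$ this is the lemma itself, so let $m\geq1$.

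Let $K$ be the algebraic closure of $\Q_p$ in $F$. It is a $p$-adic field. Choose finitely many generators of the field $F$ over $K$, and let $F_s\subset F$ be the $K$-vector space spanned by the monomials of degree at most $s$ in these generators. Then $\dim F_s\sim c\,s^m$ for some $c>0$. After clearing denominators, the equations $f_i$ of $X$ have coefficients in some $F_t$.

For $v\in F_s^{N+1}$, the condition $f_i(v)=0$ amounts to $\dim F_{d_is+t}$ forms of degree $d_i$ over $K$. Let $Y_s$ be the subscheme which all these forms define in the projective space of lines in $F_s^{N+1}$. Since $\sum d_i^{m+2}<N+1$, we have
$$\sum d_i^2\,\dim F_{d_is+t}\ <\ (N+1)\dim F_s$$
for large $s$. So Lemma \ref{lem-padic} applies to $Y_s$.

For a finite extension $K'$ of $K$, the ring $F'=F\otimes_KK'$ is a field, and there is a natural map $Y_s(K')\to X(F')$. It preserves $R$-equivalence, because a vector of polynomials in $u$ with coefficients in $F_s\otimes_KK'$ may be read over $F'$. For large $s$, any two given points of $X(F)$ come from $Y_s(K)$. This proves (c). It also shows that $X$ has a point $x_0$ over an extension $E$ of $F$ of degree prime to $\ell$.

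Let $Q$ be a closed point of $X_E$, with residue field $L$. By (c), applied over $L$, the difference between $x_0$ and the tautological $L$-point above $Q$ is killed in $\CH_0(X_L)$ by an integer prime to $\ell$. Pushing forward, the same holds for $Q-[L:E]\,x_0$ in $\CH_0(X_E)$. So the degree is injective on $\CH_0(X_E)\otimes\Z_{(\ell)}$. As $[E:F]$ is prime to $\ell$, this group contains $\CH_0(X)\otimes\Z_{(\ell)}$, and $x_0$ gives a zero-cycle on $X$ of degree prime to $\ell$. Hence
$$\deg:\CH_0(X)\otimes\Z_{(\ell)}\longrightarrow\Z_{(\ell)}$$
is an isomorphism. Letting $\ell$ vary gives (a) and (b). \qed
\end{sectionItem}

\begin{remark}\label{rem-p}
The assumption $\ell\neq p$ was used only for Gabber's theorem in the proof of Proposition \ref{prop-points}. Suppose that every smooth projective variety over a $p$-adic field admits a birational morphism, or an alteration of degree prime to $p$, from a variety with a model as in Lemma \ref{lem-model}. Then the proof gives Theorem \ref{th-main}(a) with no condition on $p$.
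\end{remark}

\begin{remark}\label{rem-sharp}
Let $K$ be a $p$-adic field and $F=K(t_1,\dots,t_m)$. Let $q$ be the tensor product of the norm form of the quaternion division algebra over $K$ with the forms $\langle1,t_1\rangle,\dots,\langle1,t_m\rangle$. It is anisotropic in $2^{m+2}$ variables, and by Springer's theorem it stays anisotropic over extensions of odd degree. Let $X\subset\PP^N_F$ be defined by the $r$ quadratic equations
$$x_0x_1=0,\qquad q(w_1)=\dots=q(w_{r-1})=0,$$
where the $w_j$ are disjoint blocks of further variables. Then $N=\sum d_i^{m+2}-2^{m+2}+1$.

The only closed points of odd degree on $X$ are $x=(1:0:\dots:0)$ and $y=(0:1:0:\dots:0)$. So a normal projective curve with a nonconstant morphism to $X$ has only finitely many closed points of odd degree. It then has none, since a divisor can be moved off any finite set. Hence $x$ has an even coefficient in every zero-cycle on $X$ which is rationally equivalent to zero. In particular $x-y$ is a nonzero element of $A_0(X)$.
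\end{remark}

\end{document}
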